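\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\renewcommand{\i}{\mathrm i}
\renewcommand{\d}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vN}{\mathcal N}
\newcommand{\vS}{\mathcal S}
\newcommand{\vE}{\mathcal E}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1.}\quad}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cond}[thm]{Condition}
\numberwithin{equation}{section}

\title[Decay thresholds on manifolds with ends]{Decay thresholds for absolutely
continuous spectrum on manifolds with ends}
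\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how fast a potential must decay, when none of its derivatives is
controlled, in order to preserve the absolutely continuous spectrum of a
manifold with ends. If an end expands at the rate $h(r)$, this spectrum survives
with infinite multiplicity under every potential bounded by $h^{1/2}p$, where $p$
is decreasing and square integrable. For ends growing like $\exp(r^\alpha)$ the
resulting decay exponent is $1-\alpha/2$, and we prove that it is sharp: with any
smaller exponent a smooth potential can remove all absolutely continuous
spectrum. Euclidean ends of every dimension $d\ge2$ are included as the case
$\alpha=0$. In particular such a potential can shut off all transmission into a
given end.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a complete connected Riemannian manifold of dimension $d\ge2$, and
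consider
\[
H=-\Delta+V\quad\text{on }L^2(M),
\]
with $V$ real and bounded. Ito and Skibsted \cite{IS1,IS2,IS3} constructed a
complete long-range scattering theory for such operators on manifolds with
expanding ends, from Euclidean to hyperbolic ones. They also proved the conjecture
of \cite{HPW} that a wave arriving from one end is partly transmitted to each of
the others. Their conditions allow slow decay only for a part of the potential
whose derivatives are controlled. The rest has to be $O(r^{-1-\epsilon})$, however
fast the end opens. We ask what decay is really needed for scattering states to
exist.

In one dimension the absolutely continuous spectrum is stable under potentials
$O(r^{-\gamma})$ for $\gamma>1/2$ \cite{CK,Re,DK}, and not for $\gamma<1/2$, see
\cite{KLS}. An analogous stability result holds on the Cayley tree \cite{De2}.
Simon \cite{Si} conjectured that in $\R^d$ it suffices to assume
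$\int V^2(1+|x|)^{1-d}\,\d x<\infty$. Partial results were obtained under
oscillation or angular smoothness \cite{De1,Pe}; see the survey \cite{De3}. Becker
and Yang \cite{BY} have recently disproved the conjecture by a potential with pure
point spectrum. That conjecture has an integral hypothesis, and we know of no
published result that determines the critical pointwise decay on a Euclidean or
other expanding end of dimension $d\ge2$.

We show that the answer depends on the geometry in a simple way. Suppose that the
spheres of an end expand at least at the rate $h(r)$, and that $|V|\le v(r)$. Up to
mild regularity conditions, the correct replacement for Simon's hypothesis is
\begin{equation}\label{eq:law}
\int^\infty v(r)^2h(r)^{-1}\,\d r<\infty .
\end{equation}
For the metric $\d r^2+\exp(2r^\alpha)g_Y$, $0<\alpha\le1$, and $v=r^{-\gamma}$,
this means
\begin{equation}\label{eq:crit}
\gamma>\gamma_\alpha:=1-\alpha/2 .
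\end{equation}
For a Euclidean end it is \eqref{eq:crit} with $\alpha=0$. We prove that
\eqref{eq:crit} guarantees absolutely continuous spectrum of infinite
multiplicity, and that for every $\gamma<\gamma_\alpha$ there may be none at all.
Thus, on this scale of ends, the one-dimensional exponent $1/2$ is correct only for
hyperbolic ends, and the short-range exponent $1$ is correct only for Euclidean
ones. We do not treat $\gamma=\gamma_\alpha$, and in the stable case we neither
exclude singular spectrum nor construct wave operators.

The stability proof follows the scheme of Denisov \cite{De1}: subharmonicity of the
scattering amplitude in the energy, combined with semicontinuity of entropy as in
\cite{KS}. The new point is geometric. An arbitrary potential splits into a
divergence and a part that is smooth on the scale $h^{-1/2}$. These resemble the
potentials of \cite{De1} and \cite{Pe}, respectively, and the expansion of the end
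controls both under \eqref{eq:law}.

The counterexamples consist of a sequence of weak potentials that act as almost
perfect mirrors. Trapping by optical elements also underlies \cite{BY}. We use two
constructions. For $\alpha>0$, a long sequence of weak gratings produces a Riesz
product that sends different energies in different directions. Each narrow band of
energies is then reflected by random bumps of the kind used in \cite{Pea,KLS}. For
$\alpha=0$ the energies are not separated. The wave is led into thin wedges, where
it is confined by a von Neumann--Wigner potential \cite{NW}, as in a Bragg
waveguide \cite{YY}, and it turns back near the tips.

\subsection{Basic framework}

\begin{cond}\label{cond:end}
A closed subset $M_+\subseteq M$ is isometric to $[r_0,\infty)\times Y$ with the
metric $\d r^2+g_r$, and its boundary is $\{r=r_0\}$. Here $r_0\ge1$ and $Y$ is a
closed manifold. There exist a bounded $C^1$ function $h(r)>0$ and $C>0$ such that
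\[
\partial_rg_r\ge2h\,g_r,\qquad \operatorname{Ric}(g_r)\ge-Ch\,g_r,\qquad
\sup\,(1/h)'<2 .
\]
\end{cond}

The first bound is a lower bound on the Hessian of $r$. For $h=\sigma/(2r)$ the
last one is the condition $\sigma>1$ of \cite{IS2,IS3}. We denote by $\nabla'$,
$\operatorname{div}'$ and $\Delta'$ the operators of $(Y,g_r)$. As in \cite{IS3},
decay is imposed on the effective potential
\[
q=V+\tfrac14(\Delta r)^2+\tfrac12\partial_r\Delta r .
\]

\begin{cond}\label{cond:pot}
On $M_+$ there is a splitting $q=q_1(r)+q_2$ by real functions, with $q_1\in C^1$,
and a positive non-increasing $p\in L^2([r_0,\infty))$, such that
\[
|q_1'|\le p^2,\qquad |q_2|\le h^{1/2}p,\qquad |\nabla'\Delta r|\le hp .
\]
We set $\lambda_0=\lim_{r\to\infty}q_1(r)$.
\end{cond}

Sharpness will be shown for the following models.

\begin{cond}\label{cond:model}
Outside a compact set, $M$ is isometric to $[r_0,\infty)\times Y$ with the metric
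$\d r^2+f(r)^2g_Y$, where $Y$ is closed. Either $f=\exp(r^\alpha)$ with
$0<\alpha\le1$, or $f=r$ and $Y$ is a finite union of unit spheres. In the latter
case we set $\alpha=0$.
\end{cond}

For these models Condition~\ref{cond:end} holds with $h=f'/f\asymp r^{\alpha-1}$
when $r_0$ is large. We put $r=r_0$ on the compact part of $M$.

\subsection{Review of known results}

Besides elliptic regularity, unique continuation, and the standard WKB and Bessel
asymptotics \cite{Ol}, we use three facts. First, the Ricci bound in
Condition~\ref{cond:end} implies \cite[Theorem 4.7.2]{BGL}
\begin{equation}\label{eq:heat}
\|\nabla'\e^{s\Delta'}a\|_\infty\le Cs^{-1/2}\|a\|_\infty
\quad\text{for }0<s\le1/h(r).
\end{equation}
Second, for a finite discrete complex measure $\nu$ on $\R$ we have \cite{Lo}
\begin{equation}\label{eq:weak}
\Bigl|\Bigl\{E\in\R\ \Big|\ \Bigl|\int(s-E)^{-1}\,\d\nu(s)\Bigr|>t\Bigr\}\Bigr|
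\le C\|\nu\|/t .
\end{equation}
The third is Birman's decoupling principle.

\begin{lemma}\label{lem:dec}
Let $H_*$ be the Dirichlet realization of $H$ on $\{r>r_*\}\subset M_+$. Let $J$ be
multiplication by a smooth function of $r$ that is $0$ near $r_*$ and $1$ near
infinity. Then $\e^{\i tH}J\e^{-\i tH_*}$ and $\e^{\i tH_*}J^*\e^{-\i tH}$ have
strong limits as $t\to\pm\infty$ on the absolutely continuous subspaces of $H_*$
and $H$, respectively. The limits intertwine the absolutely continuous parts, and
the first one is isometric.
\end{lemma}

Indeed, by local elliptic regularity the spectral projections onto bounded
intervals map $L^2$ into $C^1_{\rm loc}$. Hence $HJ-JH_*$, placed between two such
projections, is a product of Hilbert--Schmidt operators, and $J^*J-1$ times such a
projection is compact. The local trace class theorem \cite[Chapter 6]{Ya} applies.

\section{Main results}

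\subsection{Stability for general convex ends}

\begin{thm}\label{thm:pos}
Suppose Conditions~\ref{cond:end} and \ref{cond:pot}. Then the absolutely
continuous spectrum of $H$ has infinite multiplicity at almost every energy in
$(\lambda_0,\infty)$.
\end{thm}

Nothing is assumed outside $M_+$, and $q_2$ is merely measurable. If $h$ is
constant, the condition on $q_2$ is that it has a decreasing square integrable
majorant.

\subsection{The sharp exponent}

\begin{thm}\label{thm:sharp}
Suppose Condition~\ref{cond:model}, and let $\gamma_\alpha=1-\alpha/2$.
\begin{enumerate}
\item If $\gamma>\gamma_\alpha$ and $|V|\le Cr^{-\gamma}$, then the conclusion of
Theorem~\ref{thm:pos} holds. Here $\lambda_0=0$ for $\alpha<1$, and
$\lambda_0=(d-1)^2/4$ for $\alpha=1$.
\item If $\alpha<1$ and $0<\gamma<\gamma_\alpha$, then there exists a real
$V\in C^\infty(M)$ with $|V|\le r^{-\gamma}$ such that $H$ has no absolutely
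continuous spectrum.
\end{enumerate}
\end{thm}

Assertion (1) follows from Theorem~\ref{thm:pos}, with $q_2=V$ and
$p=Cr^{-1/2-\epsilon}$ for a small $\epsilon>0$. Assertion (2) follows from
Propositions~\ref{prop:close}, \ref{prop:fast} and \ref{prop:eucl} below. For
$\alpha=1$ the exponent $1/2$ cannot be lowered either. This is classical: take a
radial potential as in \cite{KLS} and separate variables.

\subsection{Closed channels}

The next result should be compared with \cite[Corollary 2.2]{IS3}, by which every
incoming wave enters all the other ends.

\begin{corollary}\label{cor:closed}
Let $M_+$ be one end of $M$, of the form in Condition~\ref{cond:model} with
$\alpha<1$, and let $0<\gamma<\gamma_\alpha$. There exists a smooth $V$, supported
in $M_+$ and with $|V|\le r^{-\gamma}$, such that every $\psi$ in the absolutely
continuous subspace of $H$ satisfies
\[
\|1_{M_+}\e^{-\i tH}\psi\|\to0\quad\text{as }t\to\pm\infty .
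\]
\end{corollary}

If another end satisfies Conditions~\ref{cond:end} and \ref{cond:pot}, then
Theorem~\ref{thm:pos} provides many such $\psi$.

\begin{proof}
Apply Theorem~\ref{thm:sharp} to a smoothed double of $M_+$, and copy the potential
from one of its halves to $M_+$, cutting it off near $r=r_0$. By
Lemma~\ref{lem:dec} on the double, $H_*$ has no absolutely continuous spectrum for
large $r_*$. Hence on $M$ the second limit in Lemma~\ref{lem:dec} vanishes. On
compact sets $\e^{-\i tH}\psi$ tends to zero by local compactness.
\end{proof}

\section{Proofs}

\subsection{Proof of stability}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
We may assume $\lambda_0=0$. Fix a compact interval $I\subset(0,\infty)$ and
$n\ge1$. By Lemma~\ref{lem:dec} it suffices to find $r_*$ such that the absolutely
continuous spectrum of $H_*$ has multiplicity at least $n$ almost everywhere in
$I$.

Let $T$ be the closed triangle in the upper half-plane with base $I$ and base
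angles $\pi/4$, and fix an interior point $z_0$. For $z=E+\i\eta\in T$ put
$\kappa(r)=\sqrt{z-q_1(r)}$. If $r_*$ is large, then for $r\ge r_*$
\[
|\kappa|\asymp1,\qquad \Im\kappa\ge c\eta,\qquad |\kappa'|\le Cp^2 .
\]
Constants are independent of $z$ and of the radius $R$ below. Until $r_*$ is fixed
in Step IV, they are also independent of $r_*$.

\step{I}
We first split the potential. Let
\[
P(r)=p(r_0)\e^{-\int_{r_0}^rh}+\int_{r_0}^rh(s)p(s)\e^{-\int_s^rh}\,\d s .
\]
This is an average of the values of $p$ on $[r_0,r]$, and $P'=h(p-P)$. Hence
$P\ge p$ and $P$ is non-increasing. Since $\sup(1/h)'<2$, we have
$(P^2/h)'\le-cP^2+2Pp$. It follows that $P\in L^2$, and in particular
$P\le Cr^{-1/2}$.

For a function $b$ on $Y$ and $s\le r$, Condition~\ref{cond:end} gives
$|\d b|_{g_r}\le\e^{-\int_s^rh}|\d b|_{g_s}$. Therefore $|\nabla'b|\le C_bP$ for
$b\in C^\infty(Y)$, and for any $r_*\ge r_0$
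\begin{equation}\label{eq:shift}
|\nabla'a|\le hp\quad\Longrightarrow\quad
\Bigl|\nabla'\int_{r_*}^ra(s,\cdot)\,\d s\Bigr|\le P .
\end{equation}
On each sphere set $\bar q=\e^{\Delta'/h}q_2$ and
$Q=-\int_0^{1/h}\nabla'\e^{s\Delta'}q_2\,\d s$. By \eqref{eq:heat},
\[
q_2=\bar q+\operatorname{div}'Q,\qquad |\bar q|+|Q|\le Cp,\qquad
|\nabla'\bar q|\le Chp .
\]
Consequently the phase
\[
S=\int_{r_*}^r\Bigl(\kappa-\frac{\bar q}{2\kappa}\Bigr)\d s
\]
satisfies
\begin{equation}\label{eq:eik}
|\nabla'S|+|\partial_rS-\kappa|\le CP,\qquad
(\partial_rS)^2=z-q_1-\bar q+O(P^2).
\end{equation}

\step{II}
Next we truncate and conjugate the operator. Let $\jmath$ be the density of the
volume of $g_r$ with respect to that of $g_{r_0}$, and let
$\mathcal G=L^2(Y,g_{r_0})$. Multiplication by $\jmath^{1/2}$ turns $H_*$ into the
operator on $L^2((r_*,\infty);\mathcal G)$ with the form
\[
\int\bigl(\|u'\|^2+\|Du\|^2+\langle u,qu\rangle\bigr)\,\d r,\qquad
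Du=\nabla'u-\tfrac12u\nabla'\log\jmath .
\]
Since $\partial_r\log\jmath=\Delta r$, \eqref{eq:shift} gives $\|Db\|\le C_bP$ for
$b\in C^\infty(Y)$. We write $\partial u=(u',Du)$.

Define $H_R$ by replacing $D$ with $0$ and $q$ with $q_1(R)$ for $r>R$. Then
$H_R\to H_*$ in the strong resolvent sense. If $\phi$ is supported in
$[r_*,r_*+1]$, then on $[r_*,R]$ the function $u=(H_R-z)^{-1}\phi$ solves
\begin{equation}\label{eq:bvp}
\int_{r_*}^R\bigl(\langle\partial v,\partial u\rangle+\langle v,(q-z)u\rangle\bigr)\d r
-\i\kappa(R)\langle v(R),u(R)\rangle=\int\langle v,\phi\rangle\,\d r
\end{equation}
for all $v\in H^1$ vanishing at $r_*$. This is an analytic Fredholm problem on a
compact manifold. For $z\in I$, a null solution has $u(R)=0$, as one sees by taking
$v=u$ and the imaginary part. It then has $u'(R)=0$ too, and it vanishes by unique
continuation. Hence $u$ is holomorphic near $T$.

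Substitute $u=\e^{\i S}w$, and replace $v$ by $\e^{\i\bar S}v$. By \eqref{eq:eik}
the left-hand side of \eqref{eq:bvp} becomes
\begin{align*}
\mathfrak a(v,w)={}&\int_{r_*}^R\bigl(\langle\partial v,\partial w\rangle
+\i\kappa\langle v',w\rangle-\i\kappa\langle v,w'\rangle\bigr)\d r\\
&-\i\kappa(R)\langle v(R),w(R)\rangle+B(v,w).
\end{align*}
The term $\operatorname{div}'Q$ contributes
$-\int Q\cdot(\overline{Dv}\,w+\bar v\,Dw)$ to $B$. Altogether
\[
|B(v,w)|\le C\int P\bigl(\|v\|\|\partial w\|+\|\partial v\|\|w\|
+P\|v\|\|w\|\bigr)\,\d r .
\]

\step{III}
We claim that there is $C_1>0$ with the following property. Let $r_1\ge r_*$ satisfy
$C_1P(r_1)\le\eta$. Let $w$ vanish for $r\le r_1$, and suppose that
\begin{equation}\label{eq:src}
|\mathfrak a(v,w)|\le\int_{r_1}^RF(r)\bigl(\|\partial v\|+P\|v\|\bigr)\,\d r
\end{equation}
for all $v$ vanishing for $r\le r_1$. Then
\begin{equation}\label{eq:en}
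\|w(R)\|\le\e^{C/\eta}\|F\|_{L^2}.
\end{equation}

To see this, put $\varrho=\exp(-C_1\eta^{-1}\int_{r_1}^rP^2)$ and
$v=\varrho w/\bar\kappa$. Note that $|\varrho'|\le P\varrho$, and that
$\i\langle w',w\rangle-\i\langle w,w'\rangle$ is real. Hence
\begin{align*}
-\Im\mathfrak a(v,w)\ge{}&\varrho(R)\|w(R)\|^2
+\int\varrho\bigl(c\eta\|\partial w\|^2+C_1\eta^{-1}P^2\|w\|^2\bigr)\d r\\
&-C\int\varrho\bigl(P\|w\|\|\partial w\|+P^2\|w\|^2\bigr)\d r ,
\end{align*}
with $c$ and $C$ independent of $C_1$. For large $C_1$ the last integral is absorbed
by half of the preceding one. Then \eqref{eq:src} and the Cauchy--Schwarz inequality
give $\varrho(R)\|w(R)\|^2\le C\eta^{-1}\|F\|^2$, which proves \eqref{eq:en}.

A term $\int_{r_1}^{r_1+1}G\|v\|\,\d r$ may be added in \eqref{eq:src}, since it is
at most $\|G\|_{L^1}\int_{r_1}^{r_1+1}\|v'\|\,\d r$.

\step{IV}
Choose orthonormal $b_1,\dots,b_n\in C^\infty(Y)$ in $\mathcal G$. Let $\chi$ rise
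from $0$ to $1$ inside $(r_*,r_*+1)$, and set
\[
\phi_i=\bigl[\e^{\i S}(-\chi''-2\i\kappa\chi')b_i\bigr]_{z=z_0}.
\]
Let $w_i$ be the corresponding solutions, and $A_i(z)=w_i(R)$. An integration by
parts gives
\[
\mathfrak a(v,\chi b_i)=\int\bigl(\langle v,(-\chi''-2\i\kappa\chi'-\i\kappa'\chi)b_i\rangle
+\langle Dv,\chi Db_i\rangle\bigr)\d r+B(v,\chi b_i).
\]
So for $z=z_0$ the function $w_i-\chi b_i$ satisfies \eqref{eq:src} with $r_1=r_*$
and $F=CP+CP(r_*)1_{[r_*,r_*+1]}$. By \eqref{eq:en}, $A_i(z_0)\to b_i$ as
$r_*\to\infty$, uniformly in $R$. We fix $r_*$ such that
\begin{equation}\label{eq:low}
\|A_1(z_0)\wedge\dots\wedge A_n(z_0)\|\ge1/2 .
\end{equation}

For general $z\in T$ with $\eta>0$, take $r_1=r_*+1+C\eta^{-2}$, so that
$C_1P(r_1)\le\eta$. By the resolvent bound for $H_R$, the norms $\|w_i\|$ and
$\|\partial w_i\|$ on $\{r\le\min(R,r_1+2)\}$ are at most $\exp(C\eta^{-2})$. If
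$R>r_1+2$, we apply \eqref{eq:en} to $w_i$ times a cut-off that rises on
$[r_1,r_1+1]$. If $R\le r_1+2$, we use the trace inequality. In both cases
\begin{equation}\label{eq:up}
\log\|A_i(z)\|\le C\eta^{-2}.
\end{equation}

\step{V}
Let $\mu_R$ and $\mu$ be the matrix-valued spectral measures of
$(\phi_1,\dots,\phi_n)$ for $H_R$ and $H_*$. For $E\in I$ the phase $S$ is real, and
\eqref{eq:bvp} gives
\[
\pi\mu_R'(E)=\kappa(R)\bigl(\langle A_i(E),A_j(E)\rangle\bigr)_{i,j}.
\]
The function $\log\|A_1\wedge\dots\wedge A_n\|$ is subharmonic. The harmonic measure
of $T$ at $z_0$ has density $O(\eta^3)$ on the two upper sides. On $I$ it has a
continuous density $\omega$, which is positive in the interior and zero at the end
points. Thus \eqref{eq:low} and \eqref{eq:up} give
$\int_I\omega\log\det\mu_R'\,\d E\ge-C$.

For any continuous positive definite matrix function $G$ we have
$\log\det(G\mu_R')\le\operatorname{tr}(G\mu_R')$. Letting $R\to\infty$, we obtain
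\begin{equation}\label{eq:ent}
\int_I\omega\log\det G\,\d E\le C+\int_I\omega\operatorname{tr}(G\,\d\mu).
\end{equation}
Suppose that $\det\mu'=0$ on a subset of $I$ of positive measure. By Lusin's theorem
there is a compact set $I_0$ of positive measure, null for the singular part of
$\mu$, on which there is a continuous unit vector field $e$ with $\mu'e=0$. Extend
$e$ continuously. Use $G=1+t\zeta ee^*$ in \eqref{eq:ent}, with cut-offs $\zeta$
decreasing to $1_{I_0}$. This gives $\log(1+t)\int_{I_0}\omega\le C'$ for all $t>0$,
which is absurd. Hence $\mu'$ has rank $n$ almost everywhere in $I$.
\end{proof}

\subsection{Mirrors remove the absolutely continuous spectrum}

From now on we assume Condition~\ref{cond:model} with $\alpha<1$, and $|V|\le1$. On
the end we multiply functions by $f^{(d-1)/2}$, so that
\[
H=-\partial_r^2-f^{-2}\Delta_Y+q_0(r)+V .
\]
Here $q_0$ is a symbol of order $2\alpha-2$. In particular $q_0'$ and $f^{-2}$ are
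integrable.

Let $\|\cdot\|_{-2}$ be the norm dual to that of $\mathcal D(\Delta)$. For $E$ in a
compact interval $I\subset(0,\infty)$ and $0<\eta\le1$ we put
\[
\vN_{E,\eta}(\Phi)=\eta^{1/2}\|(H-E-\i\eta)^{-1}\Phi\|,\qquad
\|\Phi\|_*^2=\int_I\vN_{E,\eta}(\Phi_E)^2\,\d E .
\]
In the second expression $\Phi$ may depend on $E$. By the spectral theorem,
\begin{equation}\label{eq:N12}
\vN_{E,\eta}\bigl((H-E)w\bigr)\le\eta^{1/2}\|w\|,\qquad
\vN_{E,\eta}(\Phi)\le\eta^{-1/2}\|\Phi\| .
\end{equation}
Also $\|\Phi\|_*\le C\|\Phi\|_{-2}$ if $\Phi$ is independent of $E$, where $C$ does
not depend on $V$ or $\eta$. By Minkowski's inequality,
\begin{equation}\label{eq:N3}
\Bigl\|\int c(s,E)\Phi_s\,\d s\Bigr\|_*\le
C\int\sup_E|c(s,E)|\,\|\Phi_s\|_{-2}\,\d s ,
\end{equation}
and likewise for sums. Writing $\Phi_E$ as an integral of its derivative, we deduce
\begin{equation}\label{eq:N4}
\|\Phi\|_*\le C\sup_E\bigl(\|\Phi_E\|_{-2}+\|\partial_E\Phi_E\|_{-2}\bigr).
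\end{equation}

For $a,a'\in L^2(Y)$ let $\Gamma_R(a,a')=-a'\delta(r-R)-a\,\delta'(r-R)$. Then
\[
(H-E)(1_{r>R}u)=1_{r>R}(H-E)u+\Gamma_R(u(R),u'(R)).
\]
The ends have bounded geometry, so the trace inequality gives
$\|\Gamma_R(a,a')\|_{-2}\le C(\|a\|+\|a'\|)$ uniformly in $R$.

\begin{defn}
We say that \emph{mirrors of decay $\gamma$ exist} if the following holds for every
$I$, every finite set of real functions $b\in C^\infty(Y)$, every $\varepsilon>0$
and all large $R$. There are a radius $R'$, a real
$W\in C_{\rm c}^\infty(\{R<r<R'\})$ with $|W|\le r^{-\gamma}$, a number
$\eta\le\varepsilon/R$, a set $\vE\subseteq I$ with $|I\setminus\vE|\le\varepsilon$,
and a measurable $\Theta\colon I\to\R$, such that for each of the functions $b$
\begin{equation}\label{eq:mirror}
\bigl\|1_\vE\,\Gamma_R(b\cos\Theta,b\sin\Theta)\bigr\|_*\le\varepsilon
\end{equation}
whenever $V=W$ on $\{R<r<R'\}$.
\end{defn}

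\begin{proposition}\label{prop:close}
If mirrors of decay $\gamma\in(0,1)$ exist, then there is a smooth $V$ with
$|V|\le r^{-\gamma}$ such that $H$ has no absolutely continuous spectrum.
\end{proposition}

\begin{proof}
Let $V_0,\phi\in C_{\rm c}^\infty(M)$ with $V_0$ real and $|V_0|\le1$, and let $I$
and $\varepsilon_0>0$ be given. We shall find $V_1\in C_{\rm c}^\infty$, supported
arbitrarily far out and with $|V_1|\le r^{-\gamma}$, together with $R'$ and
$\eta\le\varepsilon_0$. They will have the property that
\begin{equation}\label{eq:goal}
\vN_{E,\eta}(\phi)\le\varepsilon_0\quad\text{for $E\in I$ outside a set of measure }
\varepsilon_0
\end{equation}
whenever $V=V_0+V_1$ on $\{r<R'\}$.

This suffices. We iterate with $\varepsilon_0\to0$, placing each new piece beyond
the previous $R'$. We let $\phi$ run through a countable total set and $I$ through an
exhaustion of $(0,\infty)$, with every pair occurring infinitely often. Now
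$\vN_{E,\eta}(\phi)^2=\Im\langle\phi,(H-E-\i\eta)^{-1}\phi\rangle$ converges almost
everywhere, as $\eta\to0$, to $\pi$ times the spectral density of $\phi$. So this
density vanishes on $(0,\infty)$. The negative spectrum is discrete.

\step{I}
Fix $r_1$ such that $V_0$ and $\phi$ are supported in $\{r<r_1-1\}$. For large $R$
and $\vartheta\in\R/\pi\mathbb Z$, let $H_\vartheta$ be the self-adjoint realization
of $-\Delta+V_0$ on $\{r<R/2\}$ with the boundary condition
$u'\cos\vartheta=u\sin\vartheta$. Put $u=(H_\vartheta-E)^{-1}\phi$.

Let $(e_j)$ be the Dirichlet eigenbasis of $\{r<r_1+1\}$. By \eqref{eq:weak}, for any
$\varepsilon_1>0$ there is $C_0$, independent of $R$ and $\vartheta$, such that
$|\langle e_j,u\rangle|\le C_0j^2$ for all $j$, except for $E$ in a set of measure
$\varepsilon_1$. We call the exceptional pairs $(E,\vartheta)$ bad. For the other
pairs, $u$ is bounded in a Sobolev space of negative order. By interior regularity
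it is then bounded in every $C^k(\{r\le r_1\})$.

On the end write $u=\sum u_i(r)Y_i$, where $(Y_i)$ is a real eigenbasis of
$\Delta_Y$. Then
\[
|u_i(r_1)|+|u_i'(r_1)|\le C_1i^{-2}.
\]
Each $u_i$ solves an ordinary differential equation whose potential is of bounded
variation and tends to zero. Hence $|u_i|+|u_i'|\le C(i)$ on $[r_1,R/2]$, uniformly
in $R$.

\step{II}
Take a mirror $(W,\eta,\vE,\Theta)$ for $Y_1,\dots,Y_D$, where $D$ and $\varepsilon$
are chosen below. Fix a nonzero $\chi\in C_{\rm c}^\infty((1/2,1))$ with
$0\le\chi\le1$. For $\tau\in[0,1]$ let $\xi$ solve
\[
-\xi''+\bigl(q_0+\tau R^{-1}\chi(r/R)\bigr)\xi=E\xi,\qquad
(\xi,\xi')(R)=(\cos\Theta(E),\sin\Theta(E)).
\]
Let $\vartheta(E,\tau)$ be the angle of $(\xi,\xi')(R/2)$. On $[R/2,R]$ we have
$\xi^2+\xi'^2\asymp1$, and the Wronskian identity gives
\[
|\partial_\tau\vartheta|\asymp R^{-1}\int\chi(r/R)\xi^2\,\d r\asymp1 .
\]
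By Fubini's theorem there is $\tau$ such that $(E,\vartheta(E,\tau))$ is bad only for
$E$ in a set of measure $C_I\varepsilon_1$. We take
$C_I\varepsilon_1=\varepsilon_0/3$, and put $V_1=\tau R^{-1}\chi(r/R)+W$.

\step{III}
Let $E\in\vE$ be such that $(E,\vartheta(E,\tau))$ is not bad. The boundary condition
gives $(u_i,u_i')(R/2)=c_i(\xi,\xi')(R/2)$, with $|c_i|\le C(D)$ for $i\le D$. Set
$b=\sum_{i\le D}c_iY_i$. Define $w$ to be $u$ for $r<r_1$, $\sum_{i\le D}u_iY_i$ for
$r_1<r<R/2$, $\xi b$ for $R/2<r<R$, and $0$ for $r>R$. Then
\begin{align*}
\phi={}&(H-E)w+\sum_{i>D}\Gamma_{r_1}\bigl(u_i(r_1)Y_i,u_i'(r_1)Y_i\bigr)\\
&+1_{R/2<r<R}\,f^{-2}\xi\,\Delta_Yb+\Gamma_R(b\cos\Theta,b\sin\Theta).
\end{align*}
By \eqref{eq:N12}, \eqref{eq:N3} and \eqref{eq:mirror}, the norm $\|\phi\|_*$
restricted to these energies is at most
\[
C(D)(\eta R)^{1/2}+CC_1D^{-1}+C(D)\int_{R/2}^\infty f^{-2}\,\d r+C(D)\varepsilon .
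\]
We choose $D$ large, then $\varepsilon$ small, and then $R$ large. Chebyshev's
inequality gives \eqref{eq:goal}.
\end{proof}

\subsection{Mirrors on rapidly growing ends}

\begin{proposition}\label{prop:fast}
If $0<\alpha<1$ and $\gamma<\gamma_\alpha$, then mirrors of decay $\gamma$ exist.
\end{proposition}

Put $\beta=1-\alpha$, and choose $\gamma_1$ with
$\max(\gamma,\beta)<\gamma_1<(1+\beta)/2$. We set
\[
\epsilon=R^{-\gamma_1},\qquad L=R^\beta,\qquad K=\epsilon L .
\]
Then $K$, $L^{-1}$ and $L/(K^2R)$ are negative powers of $R$. Let $\lambda$ be a
positive power of $R$ so small that all three are at most $\lambda^{-1000}$.

The potential will be $O(\epsilon)$ and supported in $R<r<CR$, where
$h\asymp1/L$. All estimates are uniform for $E=k^2\in I$ as $R\to\infty$.
\emph{Negligible} means $O(R^{-20})$.

Let $y$ be an outgoing solution of $-y''+q_0y=Ey$ with $\Im(\bar yy')=1$. Given
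$\rho\in[R,CR]$ and $n>0$, put $\theta(r)=n/f(r)$. We assume that
$\theta=\theta(\rho)$ is at most $\lambda^{-50}$. Let $\vS$ be the class of functions
with $F^{(j)}=O((\theta^2+L^{-1})^j)$ on $[\rho,\rho+L]$ for every $j\ge0$. For a
bounded integer $m$, let $y_m$ solve the equation for $y$ with
$q_0+m^2\theta(r)^2$ in place of $q_0$, with $y_m/y\to1$ at infinity.

The WKB expansion shows that $y'/y=\i k+O(L^{-1})$ and $|y|^2=k^{-1}+O(L^{-1})$, and
that these two functions and $y_m/y$ belong to $\vS$. For $r\ge\rho$ it also gives
$(y_m/y)'=O(\theta(r)^2)$ and
\begin{equation}\label{eq:wkb}
\begin{gathered}
y_1/y=\e^{\i\Psi}\bigl(1+O(\theta^2)\bigr),\\
\Psi(r,E)=\int_r^\infty\Bigl(\sqrt{E-q_0(s)}-\sqrt{E-q_0(s)-\theta(s)^2}\Bigr)\d s .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:grating}
Let $U\in\epsilon\vS$ be real and supported in $(\rho,\rho+L)$. There exists a
function $a(r,t)$, a trigonometric polynomial in $t$ of bounded degree, with the
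following properties.
\begin{enumerate}
\item $a=1$ for $r\le\rho$, and $a-1$, $\partial_ra$, $\partial_ta$ are $O(K)$.
\item $\bigl(-\partial_r^2-\theta(r)^2\partial_t^2+q_0+U\cos t-E\bigr)(ya)$ is
negligible.
\item There is $a^\infty(t)$ such that $a-a^\infty$ and $\partial_ra$ are negligible
for $r\ge\rho+L\log^2R$. The mean of $|a^\infty|^2$ is $1+O(R^{-19})$, and
\begin{equation}\label{eq:signal}
a^\infty=1+s\cos t+O(K^2),\qquad
s=\frac1{2\i k}\int U\e^{-\i\Psi}\,\d r+O\bigl(K(\theta^2+L^{-1})\bigr).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Born series $u^{(0)}=y$, $u^{(l)}=\sum_{|m|\le l}u^{(l)}_m\e^{\i mt}$,
where
\[
u^{(l)}_m(r)=\frac1{2\i}\int_\rho^r\bigl(y_m(r)\overline{y_m(r')}
-\overline{y_m(r)}y_m(r')\bigr)
U(r')\,\bigl(u^{(l-1)}\cos t\bigr)_m(r')\,\d r' .
\]
We claim that $u_m^{(l)}/y\in K^l\vS+O(R^{-\infty})$. Assume this for $l-1$. The first
term has an integrand in $\epsilon K^{l-1}\vS$, so it is of the required form. In the
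second term the integrand is $y^2$ times an element of $\epsilon K^{l-1}\vS$. We
integrate by parts repeatedly, using $(y^2)'=2(y'/y)y^2$. The integral becomes $y^2$
times an element of $\epsilon K^{l-1}\vS$ supported in $\supp U$, up to
$O(R^{-\infty})$. This proves the claim. It also shows that for $r\ge\rho+L$
\[
u_m^{(l)}=c_m^{(l)}y_m+O(R^{-\infty})\,\overline{y_m},\qquad c_m^{(l)}=O(K^l),
\]
with constant coefficients.

We let $ya$ be the sum up to a fixed order $l$ with $K^l\le R^{-30}$. Then (1) and (2)
hold. For $r\ge\rho+L\log^2R$ we have $\theta(r)=O(R^{-\infty})$, which gives the
first part of (3). The mean of $|a^\infty|^2$ is computed from the flux
$\Im\int\bar uu'\,\d t$ of $u=ya$, which by (2) is conserved up to $O(R^{-19})$.
Finally $s=(2\i)^{-1}\int U\,\overline{y_1}y\,\d r$, and \eqref{eq:wkb} gives
\eqref{eq:signal}.
\end{proof}

We now choose $U$ so that $s$ is almost real and measures the energy. Let
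$I'\subseteq I$ be an interval with length $\delta$ and midpoint $E_0$. We consider
two cases:
\begin{itemize}
\item[(a)] $I'=I$ and $x=\lambda^{-60}$;
\item[(b)] $\lambda^{100}/L\le\delta\le\lambda^{-14}$ and $x=\lambda^{-12}$.
\end{itemize}
Fix a nonzero $\chi\in C_{\rm c}^\infty((0,1))$ with $\chi\ge0$, and put
\[
U(r)=\epsilon\chi'\bigl((r-\rho)/L\bigr)\cos\Psi(r,E_0).
\]
We choose $n$ such that
$\mathfrak t:=\int\chi((r-\rho)/L)\theta(r)^2\,\d r\asymp\theta^2L$ equals $x$ in
case (a) and $x/\delta$ in case (b). Then $\theta^2+L^{-1}=O(x^2)$. We claim that for
$E\in I'$
\begin{equation}\label{eq:s}
s=Kx\,\mathsf m(E)+O(Kx^2),\qquad
\mathsf m(E)=\begin{cases}-1/(4E)&\text{in case (a)},\\
(E-E_0)/(16E_0^2\delta)&\text{in case (b)}.\end{cases}
\end{equation}

Indeed, let $T(r)=\int_r^\infty\theta(r')^2\,\d r'$. Then $\Psi=T/(2k)$ and
$\partial_E\Psi=-T/(4k^3)$, up to relative errors $O(\theta^2+L^{-1})$. Moreover
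\[
\int\chi'\bigl((r-\rho)/L\bigr)\d r=0,\qquad
\int\chi'\bigl((r-\rho)/L\bigr)T(r)\,\d r=L\mathfrak t .
\]
In case (a) we insert $\e^{-\i\Psi}\cos\Psi(\cdot,E_0)=1-\i T/(2k)+O(x^2)$ in
\eqref{eq:signal}. In case (b) we have
\[
2\e^{-\i\Psi}\cos\Psi(\cdot,E_0)=1+\frac{\i(E-E_0)T}{4E_0^{3/2}}+O(x^2)
+\e^{-\i(\Psi+\Psi(\cdot,E_0))}.
\]
The last term contributes $O(KR^{-\infty})$ by integration by parts, because
$\theta^2L\ge c\lambda^2$. This proves \eqref{eq:s}.

Choose a point in each component of $Y$, and let $S$ be the distance to that point.
Then $S$ is smooth, with $|\nabla S|=1$, on an open set $Y_0$ of full measure. Fix
$\zeta\in C_{\rm c}^\infty(Y_0)$ with $0\le\zeta\le1$ and $\|1-\zeta\|_{L^2}$ small.
We call a real function $B$ supported in $\supp\zeta$ \emph{slow at $\rho$} if
\[
\|B\|_{L^2}\le C,\qquad |B|\le\e^{o(R^\alpha)},\qquad
f(\rho)^{-j}|\nabla^jB|\le\e^{-cR^\alpha}\quad(j=1,2).
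\]

\begin{lemma}\label{lem:round}
Let $I'$ and $x$ be as in {\rm(a)} or {\rm(b)}, and let $\rho\in[R,CR]$. Divide $I'$
into equal intervals $I''$ of length $\asymp\delta x^{1/4}$. There exist a smooth real
$W_{I'}=O(\epsilon)$ on $\R\times Y_0$, supported in $\rho<r<\rho+R$, and functions
$\zeta_{I''}\in C^\infty(Y_0;[0,1])$ with disjoint supports, with the following
property.

For $E\in I'$ outside a set of measure $C\delta/\lambda$ there is
$\vartheta(E)\in\R$ such that, for every $B$ slow at $\rho$, there is a function $u$
on $[\rho,\rho+3R]\times Y$, supported over $\supp B$, with
\[
\|u\|^2\le CR,\qquad \|(-\Delta+W_{I'}-E)u\|^2\le C\lambda^{-4}R^{-1}.
\]
Near $r=\rho$ it equals $yB$, and near $r=\rho+3R$ it equals $\e^{\i\vartheta}yB'$.
Here $B'$ is slow at $\rho+3R$, and $\zeta_{I''}=1$ on $\supp B'$ for the interval
$I''$ containing $E$.
\end{lemma}

\begin{proof}
\step{I}
Let $N=\lceil K^{-2}x^{-3}\rceil$. Then $N\le R^\alpha\lambda^{-800}$. For
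$1\le j\le N$ we make the above choice at $\rho_j=\rho+2jL\log^2R$, obtaining $n_j$,
$U_j$ and $a_j$. Note that $\rho_N\le\rho+R/2$ and $n_{j-1}/n_j=O(R^{-\infty})$. Set
\[
W_{I'}=\sum_jU_j(r)\cos(n_jS),\qquad u_1=yB\prod_ja_j(r,n_jS).
\]
We compute $(-\Delta+W_{I'}-E)u_1$ by the product rule.
\begin{itemize}
\item The terms involving one factor $a_j$ are $|u_1|$ times a negligible quantity,
by Lemma~\ref{lem:grating}(2) and $|\nabla S|=1$. The term containing $\Delta_YS$ has
an extra factor $1/f$.
\item The terms with derivatives on two factors $a_i$ and $a_j$, $i<j$, are supported
in $r\ge\rho_j$. There $\partial_ra_i$ and $n_i/f$ are negligible.
\item The terms with derivatives on $B$ are $O(\e^{-cR^\alpha})$, since the product
is at most $\e^{CN}$.
\end{itemize}
Hence the total is $O(R^{-18})|u_1|+O(\e^{-cR^\alpha})$.

\step{II}
Let $G_1,\dots,G_N$ be positive $2\pi$-periodic functions with
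$|\log G_j|+|G_j'|\le C$, and let $\overline G_j$ denote their means. We claim that
\begin{equation}\label{eq:prod}
\int_YB^2\prod_jG_j(n_jS)
=\bigl(1+O(R^{-20})\bigr)\|B\|^2\prod_j\overline G_j+O(\e^{-cR^\alpha}).
\end{equation}
Put $\Pi_j=B^2\prod_{i\le j}G_i(n_iS)$ and $n_0=1$. Then
$|\nabla\Pi_{j-1}|\le Cn_{j-1}\Pi_{j-1}+\e^{CN}|\nabla B^2|$. If $\widetilde G_j$ is
a periodic primitive of $G_j-\overline G_j$, then
\[
(G_j-\overline G_j)(n_jS)=n_j^{-1}\nabla S\cdot\nabla\bigl[\widetilde G_j(n_jS)\bigr].
\]
An integration by parts gives
\[
\int\Pi_j=\bigl(\overline G_j+O(n_{j-1}/n_j)\bigr)\int\Pi_{j-1}+O(\e^{-cR^\alpha}),
\]
and \eqref{eq:prod} follows by induction.

At each radius at most one factor $a_j$ differs from both $1$ and $a_j^\infty$ by
more than a negligible amount. So \eqref{eq:prod} implies
$\|u_1(r)\|_{L^2(Y)}\le C$.

\step{III}
Let $A=\prod_ja_j^\infty(n_jS)$. Let $X_j(t)$ be real and bounded in $C^1$, with
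$\int X_j|a_j^\infty|^2\,\d t=0$. We apply \eqref{eq:prod} with
$G_j=|a_j^\infty|^2$, multiplied by $C+X_j$ for at most two indices $j$. This shows
that the cross terms in the following integral are negligible, so that
\begin{equation}\label{eq:var}
\int_Y\Bigl(\sum_jX_j(n_jS)\Bigr)^2|BA|^2\le C\sum_j\|X_j\|_\infty^2+O(R^{-18}).
\end{equation}

We use this twice. By \eqref{eq:signal} and \eqref{eq:s}, the mean of $\cos t$ with
the weight $|a_j^\infty|^2$ is $Kx\,\mathsf m(E)+O(Kx^2)$. Hence the function
\[
Z=(NKx)^{-1}\sum_j\cos(n_jS),
\]
which does not depend on $E$, satisfies
\begin{equation}\label{eq:Z}
\int_Y|Z-\mathsf m(E)|^2|BA|^2\le C(NK^2x^2)^{-1}+Cx^2\le Cx .
\end{equation}
Next, $\arg a_j^\infty=O(Kx^2)$ by \eqref{eq:s}. Let $\vartheta(E)$ be the sum of the
weighted means of these arguments. Then \eqref{eq:var} gives
\begin{equation}\label{eq:arg}
\bigl\|BA-\e^{\i\vartheta}B|A|\bigr\|^2\le CNK^2x^4+O(R^{-18})\le Cx .
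\end{equation}

Let $\chi_0\in C_{\rm c}^\infty((-2,2);[0,1])$ be equal to $1$ on $[-1,1]$, and put
\[
B'=B|A|\,\chi_0\bigl(x^{-1/3}(Z-\mathsf m(E))\bigr).
\]
By \eqref{eq:Z} and \eqref{eq:arg},
$\|BA-\e^{\i\vartheta}B'\|\le Cx^{1/6}\le C\lambda^{-2}$. The function $B'$ is slow
at $\rho+2R$, because $n_N\le\e^{-cR^\alpha}f(\rho+2R)$ and $N=o(R^\alpha)$. We
define $u$ by passing from $u_1$ to $\e^{\i\vartheta}yB'$ with a cut-off in $r/R$
inside $(\rho+2R,\rho+3R)$. This produces an error of squared norm
$O(\lambda^{-4}R^{-1})$.

Finally, $|\mathsf m'|\asymp1/\delta$. We discard the energies within
$C\delta x^{1/3}$ of the end points of the intervals $I''$. They form a fraction
$O(x^{1/12})=O(\lambda^{-1})$ of $I'$. We then take for $\zeta_{I''}$ a suitable
cut-off in $Z$, supported in the interior of $\mathsf m(I'')$.
\end{proof}

\begin{lemma}\label{lem:bumps}
Let $I'\subseteq I$ have length $\delta\in[\lambda^{96}/L,\lambda^{100}/L]$, and let
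$\rho\in[R,CR]$. There exists a smooth $W_{I'}(r)=O(\epsilon)$, supported in
$(\rho,\rho+R-1)$, with the following property. For $E\in I'$ outside a set of
measure $C\delta/\lambda$, the equation $-\xi''+(q_0+W_{I'})\xi=E\xi$ has a real
solution such that
\[
\xi=\Re(\e^{\i\varphi}y)\ \text{ for }r\le\rho,\qquad
\int_\rho^{\rho+R}\xi^2\,\d r\le\lambda R ,
\]
for some $\varphi\in\R$, and such that $\xi$ and $\xi'$ are negligible on
$[\rho+R-1,\rho+R]$.
\end{lemma}

\begin{proof}
Let $k_0^2$ be the midpoint of $I'$. Put $\ell=c/\delta$ with $c$ small,
$\nu=\epsilon\ell$ and $N=\lceil\nu^{-2}\log^2R\rceil$. Then $\nu$ and $1/\ell$ are
$O(\lambda^{-1})$, and $N\ell\le\lambda^{101}L/K^2=o(R)$. Let $W=W_{I'}$ be the sum of
the $N$ consecutive bumps
\[
\epsilon\chi\bigl((r-\rho)/\ell-j\bigr)\cos(2k_0r+\phi_j),\qquad 0\le j<N ,
\]
where the phases $\phi_j$ are independent and uniformly distributed.

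Write $(\xi,\xi')=\Re(\mathsf c\,y,\mathsf c\,y')$. Then
\[
\mathsf c'=-\tfrac\i2W\bigl(|y|^2\mathsf c+\bar y^2\bar{\mathsf c}\bigr).
\]
Crossing a bump from right to left maps $\mathsf c$ to
$\mathsf a\mathsf c+\mathsf b\bar{\mathsf c}$, where
$|\mathsf a|^2-|\mathsf b|^2=1$. The integral of $W|y|^2$ over any part of a bump is
$O(\epsilon)$. The logarithmic derivative of $\bar y^2\e^{2\i k_0r}$ is $O(\delta)$.
Therefore the Born series gives
\[
\bar{\mathsf a}\mathsf b=\mathsf b_1+O(\nu^2/\ell+\nu^3),\qquad
\mathsf b_1=\tfrac\i2\int W\bar y^2\,\d r=\e^{\i\phi_j}\nu_j+O(\epsilon),
\]
where $\nu_j$ is non-random and $|\nu_j|\asymp\nu$. Also $\mathbb E\,\mathsf b_1=0$.

The bump multiplies $|\mathsf c|^2$ by $1+X$, where
$X=2|\mathsf b|^2+2\Re(\bar{\mathsf a}\mathsf b\,\bar{\mathsf c}/\mathsf c)=O(\nu)$.
Conditionally on the bumps to its right, both $\mathbb EX$ and $\mathbb EX^2$ equal
$2|\nu_j|^2+O(\nu^2/\lambda)$. Thus
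\[
\mathbb E(1+X)^{-1}=1+O(\nu^2/\lambda),\qquad
\mathbb E(1+X)^{-1/2}\le1-c\nu^2 .
\]
Start with $\mathsf c=1$ to the right of all the bumps. Since
$N\nu^2\asymp\log^2R$, we obtain
\[
\mathbb E|\mathsf c(r)/\mathsf c(\rho)|^2\le C\quad\text{for all }r\ge\rho,\qquad
\mathbb E|\mathsf c(\rho)|^{-1}\le\e^{-c\log^2R}.
\]
We divide $\xi$ by $|\mathsf c(\rho)|$. For each $E$, Markov's inequality shows that
the conclusion fails with probability $O(\lambda^{-1})$. Fubini's theorem then
provides the phases.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fast}]
We apply Lemma~\ref{lem:round} to $I$ at $\rho=R$, then to each of its subintervals
at $\rho=4R$, and so on. The lengths of the intervals are $\asymp\lambda^{-15}$ after
the first round, and they shrink by a factor $\asymp\lambda^{-3}$ in each further
one. After a bounded number of rounds they satisfy the hypothesis of
Lemma~\ref{lem:bumps}, which we apply last.

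Each $W_{I'}$ is multiplied by a fixed cut-off in $C_{\rm c}^\infty(Y_0;[0,1])$ that
equals $1$ on $\supp\zeta$. It is also multiplied by the functions $\zeta_{I''}$ of
$I'$ and of all its ancestors. In a given round these products have disjoint
supports. So the sum $W$ of all the terms is smooth and $O(\epsilon)$, and
$|W|\le r^{-\gamma}$ for large $R$. The discarded energies have measure
$O(\lambda^{-1})$.

For any other $E$, start with $B=\zeta b$, and join the functions $u$ given by
Lemma~\ref{lem:round} along the intervals that contain $E$. On their supports, $W$
agrees with the corresponding $W_{I'}$. The result ends as $\e^{\i\vartheta}yB'$,
with $B'$ real and $\vartheta$ independent of $b$. Multiply it by
$\e^{\i(\varphi-\vartheta)}$ and take the real part. Continue it by $\xi B'$, and
cut off on the last unit interval. We obtain a function $w$ supported in
$\{R\le r\le CR\}$ such that
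\[
(H-E)w=c(E)\,\Gamma_R(\zeta b\cos\Theta,\zeta b\sin\Theta)+F .
\]
Here $c(E)\asymp1$, $\Theta$ is independent of $b$, $\|w\|^2\le C\lambda R$ and
$\|F\|^2\le C\lambda^{-4}R^{-1}$.

Take $\eta=\lambda^{-2}R^{-1}$. By \eqref{eq:N12},
\[
\vN_{E,\eta}\bigl(\Gamma_R(\zeta b\cos\Theta,\zeta b\sin\Theta)\bigr)
\le C\lambda^{-1/2}.
\]
By \eqref{eq:N3}, replacing $\zeta b$ by $b$ costs $C\|(1-\zeta)b\|$. This is
arbitrarily small by the choice of $\zeta$, and \eqref{eq:mirror} follows.
\end{proof}

\subsection{Mirrors on Euclidean ends}

\begin{proposition}\label{prop:eucl}
If $\alpha=0$ and $\gamma<1$, then mirrors of decay $\gamma$ exist.
\end{proposition}

\begin{proof}
We use the same construction in each end, so we may work in $\R^d$. Choose
$\delta>0$ with $\gamma_1:=1-4\delta>\max(\gamma,0)$, and set
\[
\theta=R^{-1/2+\delta},\qquad w_0=R^{1/2-2\delta}.
\]
We also use a small number $\varsigma>0$, fixed before $R$, and a radius $R_1$,
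chosen very large depending on $R$. The constants in Steps I--III may depend on
$\varsigma$.

\step{I}
We begin with a transversal mode. Choose $F\in C_{\rm c}^\infty(\R;[0,1])$, equal to
$1$ on $[-1,1]$ and supported in $[-1-\varsigma,1+\varsigma]$, such that
$|F'|+|F''|\le C_\nu F^{1-\nu}$ for every $\nu\in(0,1)$. It suffices that $F$ be
positive inside this interval and equal to $\exp(-1/(1+\varsigma-|t|))$ near its end
points. Let
\[
G(t)=\int_0^t\cos^2(\theta t')\,\d t'=\frac t2+\frac{\sin2\theta t}{4\theta}.
\]
For $w>0$ put
\begin{gather*}
\psi=w^{-1/2}\cos(\theta t)F(G/w),\qquad
\phi=w^{-1/2}\,t\sin(\theta t)F(G/w),\\
U=\frac{\cos^4\theta t}{w^2}\,\frac{F''}F(G/w)
-\frac{2\theta\sin2\theta t}{w}\,\frac{F'}F(G/w).
\end{gather*}
Direct differentiation gives
\begin{equation}\label{eq:mode}
(-\partial_t^2+U-\theta^2)\psi=0,\qquad
(-\partial_t^2+U-\theta^2)\phi=4\theta w\,\partial_w\psi .
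\end{equation}
On the support of $F(G/w)$ we have $|t|\le4w$, and also
$|t|\le(1+\varsigma)w\,(1+O(\theta^2w^2))$.

We let the width depend on a longitudinal variable $s\ge R-1$. Put
$w(s)=w_0(s/R)^{\gamma_1}$ for $s\le R_1/4$. Continue it as a non-decreasing function
that is constant for $s\ge R_1/2$, with $w\asymp w_0(s/R)^{\gamma_1}$ and
$|w^{(i)}|\le Cw/s^i$ for $s\le R_1$. Then $w^{-2}+\theta/w\le Cs^{-\gamma_1}$.

For $s\le R\log R$ we have $\theta w=o(1)$, and for $s\ge R\log R$ we have
$w/s=o(w_0/R)$. Hence on the support
\begin{equation}\label{eq:cone}
|t|\le(1+2\varsigma)w_0s/R .
\end{equation}
Let $\widetilde U$ be $U$ times a smooth cut-off that equals $1$ where
$F(G/w)\ge2s^{-4}$ and $0$ where $F(G/w)\le s^{-4}$. Then, for $\nu$ small,
\begin{equation}\label{eq:trunc}
|\widetilde U|\le Cs^{-\gamma_1+4\nu},\qquad
|\widetilde U-U|\,F(G/w)\le Cs^{-3}.
\end{equation}

\step{II}
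Next we build a wedge in a plane with coordinates $(z,x_\perp)$. We use polar
coordinates about the point $(R_1,0)$:
\[
z=R_1-\varrho\cos(t/R_1),\qquad x_\perp=\varrho\sin(t/R_1),\qquad
\varrho=R_1-s .
\]
Note that $z\ge s$ and $|x_\perp|\le|t|$. With $\Lambda=R_1/\varrho$ we have
\[
-(\partial_z^2+\partial_\perp^2)(\Lambda^{1/2}v)
=\Lambda^{1/2}\bigl(-\partial_s^2-\Lambda^2\partial_t^2-(2\varrho)^{-2}\bigr)v .
\]
Let $m=\theta R_1$ and $j(s)=c(E)\varrho^{1/2}J_m(k\varrho)$, where $J_m$ is the
Bessel function and $k^2=E$. Then
\[
j''=-Qj,\qquad Q=E-\Lambda^2\theta^2+(2\varrho)^{-2}.
\]
We choose $c(E)>0$ such that $(j,j')(R)=(\cos\Theta,\sin\Theta)$, which defines
$\Theta(E)$.

The logarithm of $Qj^2+j'^2$ varies by $O(\theta^2)$ on $\varrho\ge R_1/2$. By the
asymptotics of $J_m$ at infinity, $c(E)\asymp1$, and $|j|+|j'|\le C$ for
$s\le R_1/2$. For $s\ge R_1/2$ we use $|J_m|\le1$, which gives $|j|\le CR_1^{1/2}$.
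Let $\varrho_*=m/(20\sqrt{\max I})$. The bound $|J_m(x)|\le(x/2)^m/\Gamma(m+1)$ shows
that $j$ and $j'$ are $O(R_1^{-\infty})$ for $\varrho_*\le\varrho\le2\varrho_*$.

Set
\[
v=j\psi+j'\psi_1,\qquad \psi_1=\frac{w'}{2\theta w\Lambda^2}\,\phi .
\]
By \eqref{eq:mode}, $\Lambda^2(-\partial_t^2+U-\theta^2)\psi_1=2\partial_s\psi$.
Therefore
\begin{multline}\label{eq:res}
\bigl(-\partial_s^2-\Lambda^2\partial_t^2-(2\varrho)^{-2}+\Lambda^2U-E\bigr)v\\
=j\bigl(-\partial_s^2\psi+Q'\psi_1+2Q\,\partial_s\psi_1\bigr)
-j'\,\partial_s^2\psi_1 .
\end{multline}
This vanishes for $s\ge R_1/2$. For $s\le R_1/2$ we have $|Q'|\le C/s$ and, in
$L^2(\d t)$,
\[
\|\partial_s^i\psi\|\le Cs^{-i},\qquad
\|\partial_s^i\psi_1\|\le Cw\theta^{-1}s^{-1-i}.
\]

As the potential we take $\Lambda^2\widetilde U$. It is switched on smoothly for
$s\in[R+1,R+2]$ and switched off for $\varrho\in[\varrho_*/2,\varrho_*]$. Since
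$\Lambda\le2$ for $s\le R_1/2$ and $\Lambda\le C/\theta$ throughout,
\eqref{eq:trunc} bounds it by $r^{-\gamma}$ if $\nu$ is small and $R$, $R_1$ are
large. We cut off $v$ on $\varrho\in[\varrho_*,2\varrho_*]$.

The resulting error in the equation is a finite sum of terms $c(s,E)e(s,t)$, where
$e$ does not depend on $E$. By \eqref{eq:trunc} and \eqref{eq:res}, each of them
satisfies
\begin{equation}\label{eq:cook}
\begin{split}
\int\sup_E|c(s,E)|\,\|e(s,\cdot)\|_{L^2(\d t)}\,\d s
&\le C\Bigl(R^{-\gamma_1}+\frac{w_0}{\theta R}+\theta^{-2}R_1^{-3/2}\Bigr)\\
&=o(1).
\end{split}
\end{equation}
The function $z^{-2}v$ has the same form, and for it the integral is
$O(R^{-1}+R_1^{-1/2})$.

\step{III}
We now fill $\R^d$ with wedges. Write $x=(x',x'')\in\R^2\times\R^{d-2}$. Cover the
unit sphere, up to measure $O(\varsigma)$, by finitely many disjoint bands
$\{a_i<|x'|<(1+\varsigma)a_i\}$. Choose smooth cut-offs $\chi_i(|x'|)$, compactly
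supported in the bands, whose sum equals $1$ outside a set of measure
$O(\varsigma)$. Choose slightly larger cut-offs $\widetilde\chi_i$ in the same bands.
For $d=2$ there is one band, with $a_1=1$ and $\chi_1=\widetilde\chi_1=1$.

To the $i$-th band we attach
$n_i=\lfloor\pi a_iR/((1+3\varsigma)w_0)\rfloor$ half-hyperplanes, on which
$\arg x'$ is a multiple of $2\pi/n_i$. Near each of them write
$x=z\omega+x_\perp\mathsf n$, where $\omega$ is a unit vector in the half-hyperplane
and $\mathsf n$ is its unit normal. For large $R$ the cones
\[
\{\omega\in\supp\widetilde\chi_i,\ |x_\perp|\le(1+2\varsigma)w_0z/R\}
\]
are disjoint. Their cores $\{\chi_i(\omega)=1,\ |x_\perp|\le w_0z/R\}$ cover the
sphere up to measure $O(\varsigma)$. By \eqref{eq:cone}, each cone contains the wedge
of Step II.

In each cone let $W$ be $\widetilde\chi_i(\omega)$ times the potential of Step II,
and let
\[
u=(w_0/R)^{1/2}\,(\chi_ib)(\omega)\,z^{-(d-2)/2}\Lambda^{1/2}v(s,t).
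\]
The variable $\omega$ only adds an error $z^{-2}v$ times a bounded function of
$\omega$. So the error $(H-E)u$ in $\{r>R\}$ is a superposition of $E$-independent
densities on the surfaces $\{s=\mathrm{const}\}$, with the scalar coefficients
$c(s,E)$.

We estimate these densities in $\|\cdot\|_{-2}$ by the trace inequality along the
$s$-lines. The contributions of the disjoint cones add in square. There are
$O(R/w_0)$ cones, and this is compensated by the factor $(w_0/R)^{1/2}$. By
\eqref{eq:N3} and \eqref{eq:cook},
\[
\|1_{r>R}(H-E)u\|_*=o(1)\quad\text{as }R\to\infty .
\]

\step{IV}
It remains to compute the Cauchy data on $r=R$. There $\theta t=O(R^{-\delta})$,
$s-R=O(R^{-4\delta})$ and $w_0^{1/2}\psi_1=O(R^{-4\delta})$. Hence the Cauchy data of
$r^{(d-1)/2}u$ are
\[
(\cos\Theta,\sin\Theta)\,b\sum\chi_i(\omega)F(x_\perp/w_0)
+\mathsf r_1(E)\cos\Theta+\mathsf r_2(E)\sin\Theta ,
\]
where the sum is over the cones. The remainders $\mathsf r_1$, $\mathsf r_2$ and their
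$E$-derivatives are uniformly $o(1)$. To see this, express $j$ near $s=R$ through its
data at $R$ and the fundamental solutions, which are smooth in $E$.

The sum differs from $1$ only on a set of measure $O(\varsigma)$. Using
\eqref{eq:N12}--\eqref{eq:N4}, we conclude that
\[
\|\Gamma_R(b\cos\Theta,b\sin\Theta)\|_*\le
C\eta^{1/2}\sup_E\|1_{r>R}u\|+C\varsigma^{1/2}+o(1),
\]
with $C$ independent of $\varsigma$. We take $\varsigma$ small, then $R$ and $R_1$
large, and finally $\eta$ small. This proves \eqref{eq:mirror} with $\vE=I$.
\end{proof}

\end{document}
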